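\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\DuH}{\operatorname{DH}}

\begin{document}

\begin{center}
{\large\bf Finitely many valuations do not detect\\
constant scalar curvature K\"ahler metrics}
\end{center}
\begin{center}
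Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\footnotesize We construct a polarized manifold which has no constant scalar
curvature K\"ahler metric, but is K-polystable with respect to every filtration
defined by finitely many valuations. Hence the non-uniform Yau-Tian-Donaldson
conjecture remains false if one allows real test configurations, finitely
generated filtrations, models and divisorial measures.}
\end{abstract}

\section{Introduction}

A central problem in K\"ahler geometry is to decide by algebraic means whether a
polarized manifold $(X,L)$ has a constant scalar curvature K\"ahler (cscK) metric.
Chen-Cheng \cite{CC} reduced it to the properness of the Mabuchi K-energy, and
Jian-Shi-Song \cite{JSS} used the $J$-equation to verify properness on good minimal
models near the canonical class and on certain fibrations over curves. In general,
existence is now known to be equivalent to \emph{uniform} versions of K-stability,
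by the work of Li \cite{Li}, Boucksom-Jonsson \cite{BJ3}, Darvas-Zhang \cite{DZ} and
Trusiani \cite{Tr}. The Yau-Tian-Donaldson conjecture predicted more, namely that
nonexistence is always certified by a single algebraic degeneration. For ordinary
test configurations this was put in doubt by \cite{ACGT} and disproved by a
fivefold of Liu (see the account in \cite{TZ}). That fivefold is destabilized
by a degeneration with an irrational parameter, and Tian-Zhang \cite[Section 6]{TZ}
ask whether it is always enough to allow test configurations with real
polarizations. In this paper we show that it is not, and that the same is true for
every class of degenerations described by finitely many valuations.

Write $R_k=H^0(X,kL)$. By a filtration $\cF$ we mean a decreasing, left continuous,
multiplicative and linearly bounded $\R$-filtration of $\bigoplus R_k$. It determines a
geodesic ray, and we denote by $M(\cF)$ the slope at infinity of the K-energy along
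this ray. We say that $\cF$ is \emph{defined by finitely many valuations} if
\begin{equation}\label{fin}
\cF^\tau R_k=\{s\in R_k \mid v_i(s)+kc_i\geq\tau \text{ for } i=1,\dots,\nu\},
\end{equation}
where $c_i\in\R$ and the $v_i$ are real valuations on $X$ of linear growth, that is,
$v_i\leq Ck$ on $R_k\setminus\{0\}$. Our main result is the following.

\begin{theorem}\label{main1}
There is a smooth polarized variety $(X,L)$ such that
\begin{enumerate}
\item $c_1(L)$ contains no cscK metric;
\item $M(\cF)\geq0$ for every filtration $\cF$;
\item if $\cF$ is defined by finitely many valuations and $M(\cF)=0$, then $\cF$ is a
product. More precisely, up to a shift it is the weight filtration of an element of
the Lie algebra of a torus acting on $(X,L)$.
\end{enumerate}
\end{theorem}

No equivariance is assumed of $\cF$, and the number $\nu$ is arbitrary. Filtrations
of the form (\ref{fin}) include those of normal test configurations with rational or
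real polarization, of the models of \cite{Li}, and of the divisorial measures of
\cite{BJ2}. Every finitely generated $\R$-filtration has the same ray as one of them
\cite{BJ1}. Up to a positive normalization, $M$ is the non-Archimedean Mabuchi
functional used in these theories \cite{Li,BJ3}, and it is at most the
Donaldson-Futaki invariant for a normal test configuration. So Theorem \ref{main1}
answers the question of Tian-Zhang negatively. It also shows that uniformity cannot
be removed from the criteria by models or by divisorial measures.

The manifold $X$ is a bundle of toric manifolds over a minimal model, and we can list
all the filtrations on which $M$ vanishes. Let $\Pi$ be the moment polytope of the
fibre. A continuous convex function $u$ on $\Pi$ defines a filtration $\cF_u$, in which
$\cF_u^\tau R_k$ is the sum of the weight spaces of weight $k\alpha$ with
$-ku(\alpha)\geq\tau$.

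\begin{theorem}\label{main2}
There is a polarized toric bundle $(X,L)$ over a projective manifold with ample
canonical bundle which has the following property. Every filtration satisfies
$M(\cF)\geq0$, with equality if and only if $\cF$ has the same ray as
$\cF_{l+cu_0}$ for an affine function $l$ and some $c\geq0$. Here
\begin{equation}\label{u0}
u_0=\max\{0,\ \zeta(x)-z,\ 4|x|-3-z\},
\end{equation}
where $(x,z)\in[-2,2]\times[0,3]$ are two of the coordinates on $\Pi$, and $\zeta$ is a
real analytic function with $0<\zeta<2$, $|\zeta'|<2$, $\zeta''>0$ and $\zeta(\pm1)=1$.
\end{theorem}

Thus the only obstruction is a convex function with a curved crease.
Reduction to a polytope goes back to Donaldson \cite{D}. For bundles it is usually
carried out over products of cscK manifolds, as in \cite{ACGT,AJL}, and this yields
only special weights on $\Pi$. We use the $J$-equation on the base instead. Our base is
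fibred over a curve, as in Theorem 1.2 of \cite{JSS}, and its singular fibres are used to
prescribe the weights exactly. The use of branched covers to adjust the canonical
class is familiar (compare \cite{ADS}), and so is the specialization of a filtration by
a torus \cite{Sz,CS}.

The dimension of our example is very large, and we have not estimated it. The example is
uniruled and has continuous automorphisms, so we leave the following open.

\begin{question}
Can the manifold in Theorem \ref{main1} be chosen to be a minimal model?
\end{question}

\section{Proof}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and use additive notation
$\Phi$ for metrics on $L$, with curvature $\omega_\Phi$. Let $n=\dim X$ and fix a K\"ahler
metric $\Phi^0$. For a closed $(1,1)$-form $\eta$, the functionals $E$ and $E^\eta$ vanish at
$\Phi^0$ and have variations
$$\delta E=\int_X\delta\Phi\,\frac{\omega_\Phi^n}{n!},\qquad
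\delta E^\eta=\int_X\delta\Phi\,\eta\wedge\frac{\omega_\Phi^{n-1}}{(n-1)!}.$$
Let $\hat J_\eta=E^\eta-cE$, with $c$ chosen so that $\hat J_\eta$ is unchanged by adding
constants. For the reference form itself, $\hat J_{\omega_{\Phi^0}}=I-J\geq J/n$, where $I$ and
$J$ are the Aubin-Yau functionals. The K-energy is
$$K=\Ent+E^{-Ric(\Phi^0)}+\overline S E,\qquad
\Ent(\Phi)=\int_X\log\frac{\omega_\Phi^n}{\omega_{\Phi^0}^n}\,\frac{\omega_\Phi^n}{n!},\qquad
\overline S=-n\frac{K_X\cdot L^{n-1}}{L^n}.$$
Changing $\eta$ within its class changes $E^\eta$ by a bounded amount. We collect the
known results that we use.

\begin{theorem}\label{known}
\
\begin{enumerate}
\item[(a)] \textnormal{(\cite{BB,BBEGZ,BDL,DL})} On the finite energy space
$(\mathcal E^1,d_1)$, the K-energy is lower semicontinuous and convex along geodesics.
Bounded sets on which $K$ is bounded above are relatively compact. The distance between
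two geodesics is convex, and $d_1(\Phi,\Psi)=E(\Psi)-E(\Phi)$ if $\Phi\leq\Psi$. Rays at bounded
distance with smooth initial points have the same slope. Every point is a limit of
K\"ahler metrics along which $K$ converges. These are obtained by smoothing its
Monge-Amp\`ere measure, so they can be taken invariant under a compact torus which fixes
the point.
\item[(b)] \textnormal{(\cite{RW,BJ1})} For a filtration $\cF$, the regularized supremum
$$\Phi^\cF_t={\sup}^*\Big\{\tfrac1k\big(\log|s|^2+t\tau\big)\ \Big|\
s\in\cF^\tau R_k,\ |s|^2\leq e^{k\Phi^0}\Big\},\qquad t\geq0,$$
is a geodesic ray from $\Phi^0$, and
$E(\Phi_t^\cF)=t\,\frac{L^n}{n!}\int\tau\,d\DuH(\cF)$. Here $\DuH(\cF)$ is the limiting
distribution of the jumping numbers of $\cF$ on $R_k$, divided by $k$.
\item[(c)] \textnormal{(\cite{AJL})} Let $T$ be a maximal compact torus of automorphisms of $(X,L)$.
If $c_1(L)$ contains a cscK metric, then
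$K(\Phi)\geq c\inf_{\sigma\in T^{\mathbb C}}J(\sigma^*\Phi)-C$ for all $T$-invariant K\"ahler
metrics $\Phi$, with $c>0$.
\item[(d)] \textnormal{(\cite{Ch,SW})} Let $\omega,\eta$ be K\"ahler forms on a compact manifold of
dimension $N$, and let $\gamma=N[\eta]\cdot[\omega]^{N-1}/[\omega]^N$. Suppose that for some
$\ve>0$ we have $j\int_Z\eta\wedge\omega^{j-1}\leq(\gamma-\ve)\int_Z\omega^j$ for all subvarieties
$Z$ of dimension $0<j<N$. Then the $J$-equation
$\operatorname{tr}_{\omega'}\eta=\gamma$ has a unique solution $\omega'\in[\omega]$, and it minimizes
$\hat J_\eta$.
\end{enumerate}
\end{theorem}

We first describe toric bundles. Let $\Pi\subset\R^m$ be an integral Delzant polytope, with
lattice measure $d\sigma$ on its boundary. Let $\cC(\Pi)$ be the set of lower
semicontinuous convex functions $\Pi\to(-\infty,\infty]$ which are integrable on
$\partial\Pi$. For polynomials $p,q$ we put
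$$\cL_{p,q}(u)=\int_{\partial\Pi}up\,d\sigma-\int_\Pi uq\,d\alpha .$$
Let $B$ be a projective manifold of dimension $N$, with line bundles $L_0,N_1,\dots,N_m$ such that
$L_\alpha=L_0+\sum\alpha_iN_i$ is ample for all $\alpha\in\Pi$. These data define a toric
bundle $\pi:X\to B$ with an action of $T=(S^1)^m$, and an ample bundle $L$ with
$$R_k=\bigoplus_{\alpha\in\Pi\cap k^{-1}\mathbb Z^m}H^0(B,kL_\alpha).$$
The toric boundary $D$ has simple normal crossings, and $K_X=\pi^*K_B-D$. The
\emph{weights} of $(X,L)$ are
$$p(\alpha)=\frac{L_\alpha^N}{N!},\qquad
q(\alpha)=\frac{K_B\cdot L_\alpha^{N-1}}{(N-1)!}+\overline S\,p(\alpha).$$
The definition of $\overline S$ says exactly that $\cL_{p,q}(1)=0$.

Choose Hermitian metrics on $L_0$ and the $N_i$, and let $\theta_\alpha$ be the resulting
curvature of $L_\alpha$. On $X\setminus D$, a $T$-invariant metric is a function $\Phi(b,\rho)$ of
$b\in B$ and of the logarithms $\rho\in\R^m$ of the squared fibre norms. Its Legendre transform
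$$\phi_\alpha(b)=\inf_\rho\big(\Phi(b,\rho)-\alpha\cdot\rho\big)$$
is concave in $\alpha$. If $\Phi$ is K\"ahler, then $\theta_\alpha+dd^c\phi_\alpha>0$ is its reduced form at
level $\alpha$. We take $\Phi^0$ with $\phi^0_\alpha=\psi_\alpha-u_G(\alpha)-C|\alpha|^2$, where $u_G$ is the
Guillemin potential, $C$ is large, and $\psi$ is a smooth function on $\Pi\times B$ with
$\omega_\alpha=\theta_\alpha+dd^c\psi_\alpha>0$. Functionals on $B$ with reference form $\omega_\alpha$
will carry a subscript $\alpha$.

For a continuous convex function $v$ on $\Pi$, let
$$\Phi^v=\sup_{\alpha\in\Pi}\big(\phi^0_\alpha-v(\alpha)+\alpha\cdot\rho\big).$$
If $v$ is smooth, this adds $v$ to the symplectic potential of each fibre and leaves the reduced forms
unchanged, so $\Phi^v$ is a K\"ahler metric. In general $\Phi^v$ is a uniform limit of such
metrics.

\begin{lemma}\label{reduction}
For every continuous convex $v$ we have $\Phi^{\cF_v}_t=\Phi^{tv}$ and
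\begin{equation}\label{upper}
K(\Phi^v)\leq\cL_{p,q}(v).
\end{equation}
Let $\eta\in c_1(K_B)$. Suppose that for some $s>0$ with $s>N\max_\Pi q/p$,
\begin{equation}\label{Jb}
\hat J_{\eta-s\omega_\alpha,\,\alpha}\geq-C\qquad\text{for all }\alpha\in\Pi .
\end{equation}
Suppose also that $\cL_{p,q}\geq0$ on $\cC(\Pi)$, and that its zero set $\cZ$ consists of
continuous functions. Then every $T$-invariant geodesic ray from $\Phi^0$ has nonnegative slope,
and the slope is zero exactly for the rays $\Phi^{tu}$ with $u\in\cZ$.
\end{lemma}

\begin{proof}
Let $\Phi$ be an invariant K\"ahler metric. The projection and the moment map send
$\omega_\Phi^n/n!$ to $(\theta_\alpha+dd^c\phi_\alpha)^N/N!\ d\alpha$ on $B\times\Pi$. Replacing
$\theta_0$ by $\theta_0+t\eta$ and differentiating gives the corresponding formula for
$\pi^*\eta\wedge\omega_\Phi^{n-1}$. Also $\delta\phi_\alpha=\delta\Phi$ at corresponding points. Integrating
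along a path, we obtain
\begin{equation}\label{slices}
E=\int_\Pi E_\alpha\,d\alpha,\qquad E^{\pi^*\eta}=\int_\Pi E_\alpha^\eta\,d\alpha,\qquad
E_D=\int_{\partial\Pi}E_\alpha\,d\sigma .
\end{equation}
Here the functionals on $B$ are evaluated at $\phi_\alpha-\phi_\alpha^0$, and $E_D$ is the sum of the
energies of the restrictions of $\Phi$ to the components of $D$, which are themselves toric bundles.
Let $\psi_D=-\log|s_D|^2$, where $s_D$ is the defining section of $D$ and the norm is smooth. The
Poincar\'e-Lelong formula and $K_X=\pi^*K_B-D$ give
\begin{equation}\label{Ken}
K=\Big(\Ent-\int_X\psi_D\frac{\omega_\Phi^n}{n!}\Big)+E^{\pi^*\eta}+\overline SE-E_D+\text{const},
\end{equation}
if the norm is chosen with curvature $\pi^*\eta+Ric(\Phi^0)$.

Take $\Phi=\Phi^v$ with $v$ smooth. By (\ref{slices}), $E(\Phi^v)=-\int_\Pi vp$, and the three energy
terms in (\ref{Ken}) add up to $\cL_{p,q}(v)$. The measure $e^{\psi_D}\omega_{\Phi^0}^n$ is the product of a
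volume form on $B$ and the Haar measure of $T^{\mathbb C}$. So, up to a constant, the bracket in
(\ref{Ken}) is the integral of $-\log\det D^2_\alpha(v-\phi^0)$ against $\omega_\alpha^N/N!\ d\alpha$. This is
at most its value for $v=0$, which proves (\ref{upper}). By uniform approximation, (\ref{upper}) and
the formula for $E(\Phi^v)$ hold for continuous $v$. Comparison with $\Phi^{\max(v,v')}$ gives
\begin{equation}\label{dist}
d_1(\Phi^v,\Phi^{v'})\leq\int_\Pi|v-v'|\,p .
\end{equation}

Let $s'\in\cF_v^\tau R_k$ satisfy $|s'|^2\leq e^{k\Phi^0}$. By averaging over $T$, each weight component
$s'_\alpha$ satisfies the same bound. Hence
$\frac1k(\log|s'_\alpha|^2+t\tau)\leq\phi^0_\alpha+\alpha\cdot\rho-tv(\alpha)\leq\Phi^{tv}$. There are $O(k^m)$
components, so applying this to the powers of $s'$ gives $\Phi_t^{\cF_v}\leq\Phi^{tv}$. By
Riemann-Roch, $\DuH(\cF_v)$ is the distribution of $-v$ with respect to $p\,d\alpha$. The two metrics
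therefore have the same energy, and they coincide.

Now assume the additional hypotheses. For an invariant K\"ahler metric $\Phi$, let $u(\alpha)$ be the mean of
$-\phi_\alpha$ with respect to a fixed volume form on $B$. It is continuous and convex. Since
$\phi_\alpha-\phi^0_\alpha$ is $\omega_\alpha$-plurisubharmonic,
\begin{equation}\label{mean}
\sup_B(\phi_\alpha-\phi^0_\alpha)=-u(\alpha)+O(1),\qquad E_\alpha=-p(\alpha)u(\alpha)-J_\alpha+O(1),
\end{equation}
uniformly in $\Phi$ and $\alpha$. By (\ref{Jb}),
$$E_\alpha^\eta+\overline SE_\alpha=\hat J_{\eta,\alpha}+\frac qpE_\alpha
\geq-qu+\Big(\frac sN-\frac qp\Big)J_\alpha-C.$$
The function $e^{\psi_D/(1+\ve)}$ is integrable for every $\ve>0$. By Jensen's inequality, the bracket in
(\ref{Ken}) is at least $-\ve\Ent-C_\ve$. Altogether, for some $c>0$,
\begin{equation}\label{lower}
K(\Phi)\geq\cL_{p,q}(u)+c\int_\Pi J_\alpha\,d\alpha-\ve\Ent(\Phi)-C_\ve .
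\end{equation}

Let $\Phi_t$ be an invariant ray of slope at most zero, so that $K(\Phi_t)\leq0$. For $t\geq1$ choose
invariant K\"ahler metrics $\Psi_t$ with $d_1(\Psi_t,\Phi_t)\leq1$ and $K(\Psi_t)\leq K(\Phi_t)+1$, and let
$u_t$ be their convex functions. The energy terms in $K(\Psi_t)$ are $O(t)$, so $\Ent(\Psi_t)=O(t)$.
Then (\ref{lower}) shows that the slope is zero, that $\cL_{p,q}(u_t)=o(t)$, and that
$\int_\Pi J_\alpha=o(t)$. By (\ref{mean}) we have $\Psi_t\leq\Phi^{u_t}+C$ and
$E(\Phi^{u_t})-E(\Psi_t)=o(t)$. Hence $d_1(\Phi_t,\Phi^{u_t})=o(t)$.

Since $\sup(\Psi_t-\Phi^0)$ and $E(\Psi_t)$ are $O(t)$, the functions $u_t/t$ are uniformly bounded below
and bounded in $L^1(\Pi)$. As $\cL_{p,q}(u_t/t)\to0$, they are also bounded in $L^1(\partial\Pi)$. By
convexity along the rays from an interior point, their integrals over the $\delta$-neighbourhood of
$\partial\Pi$ are $O(\delta)$. So a subsequence converges, locally uniformly in the interior and in
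$L^1(\Pi)$, to a convex function $u$. Its lower semicontinuous extension satisfies
$u\leq\liminf u_t/t$ on $\partial\Pi$. Fatou's lemma gives $\cL_{p,q}(u)\leq0$, so $u\in\cZ$. By
(\ref{dist}), $d_1(\Phi_t,\Phi^{tu})=o(t)$ along the subsequence. This distance is convex in $t$ and
vanishes at $t=0$, so it vanishes identically. The converse follows from (\ref{upper}).
\end{proof}

The next lemma removes the assumption of invariance.

\begin{lemma}\label{rigid}
In addition to the hypotheses of Lemma \ref{reduction}, suppose that distinct elements of $\cZ$ have
distinct distributions with respect to $p\,d\alpha$. If $\cF$ is any filtration with $M(\cF)\leq0$, then
for some $u\in\cZ$ we have $\cF\subset\cF_u$, $\DuH(\cF)=\DuH(\cF_u)$ and $\Phi^\cF_t=\Phi^{tu}$.
\end{lemma}

\begin{proof}
Let $\xi\in\R^m$ have rationally independent coordinates, and let $\sigma_j\in T^{\mathbb C}$ act on
the weight $\beta$ by $e^{-j\xi\cdot\beta}$. The subspaces $\sigma_j\cF^\tau R_k$ converge to the span
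$\cF_\xi^\tau R_k$ of the components of lowest $\xi$-weight of the elements of $\cF^\tau R_k$. This is a
$T$-invariant filtration with the same jumping numbers as $\cF$.

The ray $\Phi^j_t$ of $\sigma_j\cF$ is at bounded distance from a translate of $\Phi_t^\cF$, so its slope
is at most zero and $K(\Phi^j_t)\leq0$. Also $|\Phi_t^j-\Phi^0|\leq Ct$. Fix $t$. A subsequence of
$\Phi^j_t$ converges in $d_1$ to some $\Psi$, with $K(\Psi)\leq0$ and $E(\Psi)=E(\Phi_t^{\cF_\xi})$.
Every element of $\cF_\xi^\tau R_k$ is a limit of elements of $\sigma_j\cF^\tau R_k$, so
$\Psi\geq\Phi_t^{\cF_\xi}$ by Theorem \ref{known}(b). Hence $\Psi=\Phi_t^{\cF_\xi}$, and
$M(\cF_\xi)\leq0$. Lemma \ref{reduction} gives $\Phi_t^{\cF_\xi}=\Phi^{tu_\xi}$ for some $u_\xi\in\cZ$.

Let $s\in\cF_\xi^\tau R_k$ be a nonzero section of weight $k\alpha$. After scaling $s$, we have
$\frac1k(\log|s|^2+t\tau)\leq\Phi^{tu_\xi}$. Taking Legendre transforms at $\alpha$ and letting
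$t\to\infty$ gives $\tau\leq-ku_\xi(\alpha)$. Thus $\cF_\xi\subset\cF_{u_\xi}$. The distributions of these two
filtrations are therefore ordered, and they have the same mean. So
$\DuH(\cF_{u_\xi})=\DuH(\cF_\xi)=\DuH(\cF)$, and by hypothesis $u_\xi=u$ does not depend on $\xi$.

Now let $s\in\cF^\tau R_k$ be arbitrary. Each vertex of the convex hull of its weights is the
lowest weight for some $\xi$, so it lies in the convex set $k\{u\leq-\tau/k\}$. Hence all the weights of
$s$ lie in this set, and $\cF\subset\cF_u$. The rays of $\cF$ and $\cF_u$ are ordered and have the same
energy, so they are equal.
\end{proof}

We now construct bases with prescribed weights. Fix rational affine coordinates on $\R^m$ whose origin
lies in $\Pi$. Let $\Pol_r$ be the space of polynomials of degree at most $r$, and let
$\mathsf E=\alpha\cdot\nabla$ be the Euler operator. A polynomial is called rational if its coefficients are.

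\begin{definition}
A polynomial is \emph{ridge convex} if it is the sum of an affine function, a positive definite
quadratic form, and finitely many terms $f(\lambda)$, where $\lambda$ is a linear form with
$|\lambda|<\frac1{10}$ on $\Pi$ and $f$ is a polynomial with $f''>0$ on $[-\frac12,\frac12]$.
\end{definition}

\begin{lemma}\label{base}
Let $q_*$ be rational and ridge convex. Let $r$ be sufficiently large, let $\ve>0$ be rational and
sufficiently small depending on $r$, and put $g_*=(1-\ve+\ve\mathsf E)^{-1}q_*$. Then $(g_*,q_*)$ has a
neighbourhood $\mathcal U$ in $\Pol_r\times\Pol_r$ with the following property. Given $s>0$, for all
sufficiently large integers $V$ and all rational $(g,q)\in\mathcal U$, there are $B$ and $L_\alpha$ as above such
that $N=r+1$, $K_B$ is ample, (\ref{Jb}) holds, and
$$L_\alpha^N=c\,p(\alpha),\qquad
N\frac{K_B\cdot L_\alpha^{N-1}}{L_\alpha^N}=\frac{q(\alpha)}{p(\alpha)}+c',\qquad\text{where }p=1-\frac gV,$$
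for some constants $c>0$ and $c'$.
\end{lemma}

\begin{proof}
For $1\leq k\leq r$ put
$$\beta_k(e)=\sum_{j=k}^r\binom rje^j(1-e)^{r-j},\qquad\gamma_k(e)=\int_0^e\beta_k .$$
The functions $\gamma_k''=r\binom{r-1}{k-1}e^{k-1}(1-e)^{r-k}$ are positive multiples of the Bernstein
basis. So a fixed polynomial which is positive on $[0,1]$ is a positive combination of them for all
large $r$.

A positive definite quadratic form is a positive combination of squares of arbitrarily small rational
linear forms. We can include any finite set of small rational forms among them. Split the quadratic
form in $q_*$ into two halves. In the first half include forms whose powers span all polynomials up to the
largest degree occurring in the decomposition of $q_*$. This allows us to perturb the other forms
$\lambda$ to rational ones and absorb the error. Now fix a large $r$. In the second half include forms
$\pm\lambda$ whose powers span $\Pol_r$. Writing $e=\frac12+\lambda$, we obtain finitely many pairs
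$(e_i,k_i)$ such that every $g\in\Pol_r$ near $q_*$ has the form
\begin{equation}\label{g}
g=b+\sum_ic_i\gamma_{k_i}(e_i),\qquad b\text{ affine},\quad c_i>0,
\end{equation}
with $b$, $c_i$ and $1/c_i$ bounded. Moreover the $\beta_{k_i}(e_i)$ span $\Pol_r$. For small
$\ve<\frac1{2r}$, (\ref{g}) applies to all $g$ near $g_*$. For $(g,q)$ near $(g_*,q_*)$ we can then write
\begin{equation}\label{q}
q=(1-\ve+\ve\mathsf E)g-\ve\sum_ic_i\mu_i\beta_{k_i}(e_i),\qquad|\mu_i|<\tfrac1{10}.
\end{equation}
If $g$ and $q$ are rational, we can take $b$, $c_i$ and $\mu_i$ rational.

Let $A$ be a common denominator of the $c_i$, and let $\nu=A\sum c_i$. Let $Y$ be the blow-up of
$\PP^1\times\PP^r$ along $\nu$ linear subspaces of distinct fibres $\{t\}\times\PP^r$. For each $i$, we take
$Ac_i$ of them to have codimension $k_i$ in their fibre, and we let $E_i$ be the sum of the corresponding
exceptional divisors. Let $F$ and $H$ be the pullbacks of $\mathcal O(1,0)$ and $\mathcal O(0,1)$. Define
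$$\Lambda_\alpha=A(V-b(\alpha))F+H-\sum e_i(\alpha)E_i,\qquad
\Xi=(1-\ve)AV^2F+\ve V\Big(\Lambda_0-\sum\mu_iE_i\Big).$$
Consider a centre of codimension $k$ in its fibre, whose exceptional divisor has coefficient $-e$ in $\Lambda_\alpha$.
The strict transform of that fibre has degree $\sum_{j<k}\binom rje^j(1-e)^{r-j}$ with respect to
$\Lambda_\alpha$. Since $F\cdot\Lambda_\alpha^r=1$, the exceptional divisor has degree $\beta_k(e)$.
Integrating in the $e_i$ and using (\ref{g}), we get
$$\Lambda_\alpha^{r+1}=(r+1)AVp(\alpha).$$
It follows that $\Lambda_0\cdot\Lambda_\alpha^r=AV\big((r+1)p-\mathsf Ep\big)$. With (\ref{q}), this gives
\begin{equation}\label{trace}
(r+1)\frac{\Xi\cdot\Lambda_\alpha^r}{\Lambda_\alpha^{r+1}}=(1+\ve r)V+\frac qp .
\end{equation}

The ideal of any union of the centres is generated by sections of $\mathcal O(\nu,1)$. Taking convex
combinations, we see that $\nu F+H$ minus any combination of the exceptional divisors with coefficients in
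$[0,1]$ is nef. If the coefficients lie in $(0,1)$, adding a positive multiple of $F$ gives an interior
point of the nef cone. Write
$$\Lambda_\alpha=\kappa F+\Lambda',\quad\Lambda'=\nu F+H-\sum e_iE_i,\qquad
\Xi=\kappa'F+\ve V\Xi',\quad\Xi'=\nu F+H-\sum(\tfrac12+\mu_i)E_i .$$
Then $\kappa=A(V+O(1))$ and $\kappa'=AV(V+O(1))$, with bounds uniform on $\mathcal U$ and $\Pi$. The classes
$\Lambda'$ and $2\Lambda'-\Xi'$ are nef. For large $V$, the classes $\Lambda_\alpha$, $\Xi$ and
$\Xi-s\Lambda_\alpha$ are ample.

Let $Z\subset Y$ be a subvariety of dimension $1\leq j\leq r$, and let $\delta=F\cdot H^{j-1}\cdot Z\geq0$. Since
$F^2=F\cdot E_i=0$, we have $\Lambda_\alpha^j\cdot Z=j\kappa\delta+\Lambda'^j\cdot Z$ and
\begin{align*}
j\,\Xi\cdot\Lambda_\alpha^{j-1}\cdot Z
&=\Big(\frac{\kappa'}\kappa+\ve V(j-1)\Big)j\kappa\delta+j\ve V\,\Xi'\cdot\Lambda'^{j-1}\cdot Z\\
&\leq\big(V+\ve V(r-1)+O(1)\big)\,\Lambda_\alpha^j\cdot Z .
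\end{align*}
In the last step we used $\Xi'\cdot\Lambda'^{j-1}\cdot Z\leq2\Lambda'^j\cdot Z$ and $2r\ve<1$. Compared with
(\ref{trace}), this is the inequality of Theorem \ref{known}(d) with a margin of $\ve V-O(1)$. Replacing
$\Xi$ by $\Xi-s\Lambda_\alpha$ lowers the margin by at most $rs$, so it stays positive for large $V$.

Finally, let $a$ be a large and sufficiently divisible integer. Let $B\to Y$ be the double cover branched along a
smooth member of $|2(a\Xi-K_Y)|$, and let $L_\alpha$ be the pullback of $a\Lambda_\alpha$. Then $K_B$ is the
pullback of $a\Xi$. The ratios of intersection numbers above are unchanged, as subvarieties of $B$ are finite
over their images. By Theorem \ref{known}(d), the $J$-equation for $K_B-sL_\alpha$ is solvable in
$c_1(L_\alpha)$ for each $\alpha\in\Pi$. For a smooth family of K\"ahler forms in $K_B-sL_\alpha$, the solutions
depend smoothly on $\alpha$ by the implicit function theorem. Since they minimize $\hat J$, this gives
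(\ref{Jb}).
\end{proof}

It remains to find suitable weights, and we start in the plane. Let $P=[-2,2]\times[0,3]$, with coordinates
$(x,z)$, and let $\mathbb D$ be the closed disc of radius $20$ about the origin. For a large integer $h$ put
$$d=h^7,\qquad\ell_{1},\ell_2=h^4\pm x,\qquad\ell_{3},\ell_4=h^4\pm z,\qquad
\varpi=h^{-16}\ell_1\ell_2\ell_3\ell_4,$$
$$w=\varpi^d,\qquad S=d(d+1)\sum_{j=1}^4\frac1{\ell_j},\qquad
Q=1-z\,\frac{9-x^2}8\,\frac{\varpi(x,z)}{\varpi(1,1)}.$$
As $h\to\infty$, we have $\varpi\to1$ and $w\to1$ in $C^\infty(\mathbb D)$, and
\begin{equation}\label{S}
S=\text{const}+2h^2(x^2+z^2)+o(1)\qquad\text{in }C^\infty(\mathbb D).
\end{equation}
We also allow $h=\infty$ in the definition of $Q$, with $\varpi=1$. The zero set of $Q$ in $P$ is the
graph of an analytic function $\zeta$, which converges smoothly to $8/(9-x^2)$. For large $h$ it has the
properties listed in Theorem \ref{main2}, and we define $u_0$ by (\ref{u0}).

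Divide $P$ into the three rational polygons
$$P_\pm=\{(x,z)\in P\mid\pm x\geq1,\ z\leq4|x|-3\},\qquad P_0=\overline{P\setminus(P_+\cup P_-)}.$$
For smooth functions $f,a$ on $\mathbb D$, put
$\cP_{f,a}(u)=\int_{\partial P}uf\,d\sigma-\int_Pua$.

\begin{definition}
The pair $(f,a)$ is \emph{balanced} if
\begin{enumerate}
\item[(B1)] $a=-\partial_z^2(zQ^2G)$ for a smooth function $G$ on $\mathbb D$ with $G(x,0)=f(x,0)$;
\item[(B2)] $\int_{P_i\cap\partial P}lf\,d\sigma=\int_{P_i}la$ for each $i\in\{-,0,+\}$ and each affine
function $l$.
\end{enumerate}
\end{definition}

Let $\Omega_i=P_i\cap\{z>\zeta\}$ and $\Gamma_i=P_i\cap\partial P\cap\{z>0\}$. Fix small discs $D_i$ whose doubles
lie in the interior of $\Omega_i$ for all large $h$, including $h=\infty$. For $u\in\cC(P)$, let $l_i$ be a
supporting affine function of $u$ at the centre of $D_i$. If $(f,a)$ is balanced, integration by parts on the
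vertical segments below the graph gives
\begin{equation}\label{split}
\cP_{f,a}(u)=\int_{\{0<z<\zeta\}}G\,zQ^2\,u_{zz}
+\sum_i\Big(\int_{\Gamma_i}(u-l_i)f\,d\sigma-\int_{\Omega_i}(u-l_i)a\Big).
\end{equation}
Here $u_{zz}$ is a nonnegative measure, and (B2) allows us to subtract $l_i$. Let $\cN(u)\geq0$ be the
right hand side of (\ref{split}) with $G$, $f$ and $-a$ all replaced by $1$. Then
\begin{equation}\label{dom}
|\cP_{f,a}|\leq C_{f,a}\,\cN\qquad\text{for every balanced pair.}
\end{equation}

\begin{lemma}\label{zeros}
$\cN(u)=0$ if and only if $u=l+cu_0$ with $l$ affine and $c\geq0$.
\end{lemma}

\begin{proof}
The function $u_0$ is affine on $P_\pm$, vanishes on $\Omega_0$, and is affine on each vertical segment below the
graph. This gives one implication. Conversely, suppose $\cN(u)=0$. Then $u=l_i$ on the convex hull of
$\Omega_i\cup\Gamma_i$, and we may assume $l_0=0$. Below the graph $u_{zz}=0$. The Hessian of $u$ is
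semipositive, so $u_{xz}=0$ there too, and $u_z$ is a constant $-c$. By continuity,$u=c(\zeta-z)$ below the graph for $|x|<1$, and $c\geq0$ by convexity. The function $l_\pm$ vanishes on the line
$z=\pm4x-3$. The convex hull of $\Omega_\pm\cup\Gamma_\pm$ contains an open set below the graph, so
$\partial_zl_\pm=-c$. Hence $u=cu_0$.
\end{proof}

The polynomial $Q$ was chosen so that balanced pairs can be made algebraic.

\begin{lemma}\label{algebra}
Fix a large $h<\infty$, and let $f,a'$ be rational polynomials in $(x,z)$. Then there is a rational polynomial
$q$ such that $(f,wq+a')$ is balanced. Any smooth $q$ with this property is a limit in $C^\infty(\mathbb D)$ of
such polynomials, in such a way that the functions $G$ in (B1) also converge.
\end{lemma}

\begin{proof}
Let $F_0$ be the polynomial with $\partial_z^2F_0=-a'$, $F_0(x,0)=0$ and $\partial_zF_0(x,0)=f(x,0)$. Since
$Q\equiv1$ modulo $z\varpi$, the polynomial $\Theta=z^2\varpi^{d+2}$ is a unit in $\mathbb Q[x,z]/(Q^2)$. So
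$F_0+\Theta W_0=zQ^2G_0$ for some rational polynomials $W_0$ and $G_0$, and $G_0(x,0)=f(x,0)$. The smooth $q$ for
which (B1) holds are exactly
$$q=-w^{-1}\partial_z^2\big(\Theta(W_0+Q^2W)\big),\qquad W\in C^\infty(\mathbb D),$$
with $G=G_0+z\varpi^{d+2}W$. If $W$ is a rational polynomial, then so is $q$.

Condition (B2) consists of nine inhomogeneous linear equations on $W$, with rational coefficients when $W$ is a
polynomial. Their linear parts are independent. Indeed, take a smooth function supported in $\bigcup D_i$ and
integrate it twice in $z$ from $z=0$. The result vanishes near $P\cap\{z\leq\zeta\}$, so near $P$ it is $\Theta Q^2$ times a smooth
function. As rational polynomials are dense in $C^\infty(\mathbb D)$, the rational polynomial solutions exist and are
dense among the smooth solutions.
\end{proof}

\begin{lemma}\label{plane}
For all large $h$ there is a rational polynomial $q_0(x,z)$ such that $(w,w(q_0-S))$ is balanced, the functional
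$\cP_0=\cP_{w,w(q_0-S)}$ satisfies $\cP_0\geq c\,\cN$ for some $c>0$, and $q_0$ is ridge convex on $P$.
\end{lemma}

\begin{proof}
First let $h=\infty$. The function $-\partial_z^2(zQ^2)$ is negative on the graph. So there is a smooth function
$a^-$ near $P$ which agrees with it near $\{z\leq\zeta\}$ and is negative on $\{z\geq\zeta\}$. Choose
$b_i\in C_c^\infty(D_i)$ such that $(1,a^-+\sum b_i)$ satisfies (B2). Let $\chi_i$ be a radially nonincreasing
cutoff function, equal to $1$ on $D_i$ and supported in the double of $D_i$. If $u\geq0$ is convex and vanishes at the
centre of $D_i$, its circular means are convex functions of the radius vanishing at $0$. Hence
$\int_{D_i}u\leq C\int u\,\nabla^2\chi_i$, where $\nabla^2$ is the Laplacian. Put
$$a=a^-+\sum_i(b_i-C'\nabla^2\chi_i).$$
For large $C'$, the terms in this sum make a nonnegative contribution to (\ref{split}). The pair $(1,a)$
satisfies (B2). It also satisfies (B1), with a function $G_\infty$ which is obtained near $P$ by integrating $a$
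twice in $z$ and is then extended to $\mathbb D$. This function equals $1$ near $P\cap\{z\leq\zeta\}$.

For finite $h$, take $f=w$ and $G=wG_\infty$. The equations (B2) hold up to errors which tend to zero. We
remove these errors by adding to $G$ small multiples of nine fixed functions which vanish near
$P\cap\{z\leq\zeta\}$ and on $\{z=0\}$, as in the previous proof. Since $wS$ is a rational polynomial, Lemma
\ref{algebra} then gives a rational polynomial $q_0$ for which $(w,w(q_0-S))$ is balanced, with $G\to G_\infty$ in
$C^{10}(\mathbb D)$ as $h\to\infty$. For large $h$, we have $G>0$ on and below the graph, and $w(q_0-S)-a+a^-<0$ on
each $\overline{\Omega_i}$. So (\ref{split}) gives $\cP_0\geq c\,\cN$.

By (\ref{S}), $q_0=\text{const}+2h^2(x^2+z^2)+e$, where $e$ is a polynomial bounded in $C^8(\mathbb D)$
independently of $h$. We use the basis of Logan-Shepp \cite{LS}. If $U_k$ is the Chebyshev polynomial of the second kind and
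$\lambda_{kj}=x\cos\frac{j\pi}{k+1}+z\sin\frac{j\pi}{k+1}$, then the functions $U_k(\lambda_{kj}/20)$, $0\leq j\leq k$, form an
orthonormal basis of the polynomials for the normalized area measure of $\mathbb D$. By Jackson's theorem, the
coefficients of $e$ in this basis are $O((k+1)^{-8})$, while $|U_k''|\leq(k+1)^5$ on $[-1,1]$. So $e$ is a finite sum
$\sum f_{kj}(\lambda_{kj})$ with $\sum\sup_{[-20,20]}|f_{kj}''|\leq C$, uniformly in $h$. We make each term strictly convex on
$[-20,20]$ by adding a multiple of $\lambda_{kj}^2$. The sum of these multiples is bounded, so for large $h$ what remains of
$2h^2(x^2+z^2)$ is positive definite. Since $|\lambda_{kj}/40|<\frac1{10}$ on $P$, the polynomial $q_0$ is ridge convex.
\end{proof}

We fix such an $h$ from now on. We will realize $w$ and $S$ by passing to a larger polytope. Let $\Delta_d$ be the standard $d$-simplex, and let
$$\Pi=\{(x,z,y^1,\dots,y^4)\mid(x,z)\in P,\ y^j\in\ell_j(x,z)\Delta_d\}.$$
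This is an integral Delzant polytope of dimension $m=4d+2$. After a rational affine change of the
coordinates $y^j$, we may assume that $\Delta_d$ has its barycentre at the origin. We call a function on $\Pi$
or on $\Delta=\Delta_d^4$ \emph{symmetric} if it is invariant under permutations of the vertices of each of the four simplices.
Let
$$\cZ=\{l+cu_0\mid l\text{ is affine on }\Pi,\ c\geq0\}.$$

\begin{lemma}\label{polytope}
There is a symmetric, rational, ridge convex polynomial $q_*$ on $\Pi$ with the following property. For every
symmetric rational polynomial $g$ there is a rational polynomial $q_g$, of degree bounded in terms of $\deg g$, such
that for all sufficiently small $|t|$ the functional $\cL_{1+tg,\,q_*+tq_g}$ is nonnegative on $\cC(\Pi)$ and has zero set
$\cZ$.
\end{lemma}

\begin{proof}
Identify $\Pi$ with $P\times\Delta$ by $y^j=\ell_j\vartheta^j$. Write $\langle\cdot\rangle$ for the mean over $\Delta$, and
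$\langle\cdot\rangle_j$ for the mean over $\{\vartheta^j\in\partial\Delta_d\}$ with respect to lattice measure. For fixed $\vartheta$, the
identification is affine in $(x,z)$. Hence $\langle u\psi\rangle\in\cC(P)$ for every $u\in\cC(\Pi)$ and every bounded
$\psi(\vartheta)\geq0$. Up to a common positive factor, which we omit,
\begin{equation}\label{fubini}
\int_\Pi u=\int_Pw\langle u\rangle,\qquad
\int_{\partial\Pi}u\,d\sigma=\int_{\partial P}w\langle u\rangle\,d\sigma
+\sum_j\int_P\frac{d(d+1)w}{\ell_j}\langle u\rangle_j .
\end{equation}
By the divergence theorem and convexity,
$$\cS_j:=\langle u\rangle_j-\langle u\rangle=\tfrac1d\langle\vartheta^j\cdot\nabla_{\vartheta^j}u\rangle\geq0 .$$
Put $\cS=\sum\cS_j$. If $u\geq0$ on a slice $\{(x,z)\}\times\Delta$ and $u$ vanishes at its centre, then
$\langle u\rangle\leq d\,\cS$ and $\langle u\rangle_j\leq(d+1)\cS$ on that slice. Symmetric measures annihilate linear functions of
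$\vartheta$. So, subtracting a supporting function, we find that for bounded symmetric $\psi$ and every $u\in\cC(\Pi)$,
\begin{equation}\label{sym}
\langle u\psi\rangle=\langle\psi\rangle\langle u\rangle+O(\cS),\qquad
\langle u\psi\rangle_j=\langle\psi\rangle_j\langle u\rangle+O(\cS).
\end{equation}

Define $\cR(u)=\cP_0(\langle u\rangle)+\int_P\cS\geq0$. If $\cR(u)=0$, then $u$ is affine on the slices. Its Hessian is
semipositive, so $u$ is the sum of a linear function of $y$ and a function of $(x,z)$. By (\ref{dom}) and Lemmas
\ref{zeros} and \ref{plane}, the zero set of $\cR$ is $\cZ$. By (\ref{fubini}),
$$\cL_{1,q_0}(u)=\cP_0(\langle u\rangle)+\sum_j\int_P\frac{d(d+1)w}{\ell_j}\,\cS_j,$$
and this is bounded above and below by positive multiples of $\cR(u)$.

Let $|\cdot|^2$ be a rational positive definite quadratic form on $\R^d$ which is invariant under the symmetries of
$\Delta_d$. Put
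$$q_*=q_0+\delta\sum_j\big(|y^j|^2-\langle|\vartheta^j|^2\rangle\ell_j^2\big).$$
For small rational $\delta>0$, this is ridge convex, and by (\ref{sym}) the functional $\cL_{1,q_*}$ is still
comparable to $\cR$. It is now enough to find $q_g$ with $|\cL_{g,q_g}|\leq C\cR$. The bound on its degree follows by making
this choice on a basis and extending linearly.

The polynomial $g$ is a finite sum of terms $f(x,z)\psi(\vartheta)$, where $f$ and $\psi$ are rational polynomials, $\psi$ is
symmetric and $|\psi|\leq1$ on $\Delta$. By Lemma \ref{algebra}, there is a rational polynomial $a$ such that $(wf,a)$ is balanced.
Applying (\ref{dom}) and Lemma \ref{plane} to the two convex functions $\langle u(1\pm\psi)\rangle$ gives
$$\Big|\int_{\partial P}wf\langle u\psi\rangle\,d\sigma-\int_Pa\langle u\psi\rangle\Big|
\leq C\sum_\pm\cP_0\big(\langle u(1\pm\psi)\rangle\big)=2C\,\cP_0(\langle u\rangle).$$
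Together with (\ref{fubini}) and (\ref{sym}), this shows that
$$\int_{\partial\Pi}ug\,d\sigma=\int_P\tilde a\,\langle u\rangle+O(\cR(u))$$
for some rational polynomial $\tilde a(x,z)$. By Lemma \ref{algebra}, we can choose a rational polynomial $q_g(x,z)$ such that
$(0,wq_g-\tilde a)$ is balanced. Then (\ref{dom}) gives $|\cL_{g,q_g}|\leq C\cR$.
\end{proof}

The functional $\cL_{p,q}$ depends only on the boundary values of $p$. We use the remaining freedom to arrange the
hypothesis of Lemma \ref{rigid}.

\begin{lemma}\label{generic}
There is $r_0$ with the following property. For every polynomial $p_0>0$ on $\Pi$, there are arbitrarily small rational
$p'\in\Pol_{r_0}$ vanishing on $\partial\Pi$ such that distinct elements of $\cZ$ have distinct distributions with respect to
$(p_0+p')\,d\alpha$.
\end{lemma}

\begin{proof}
Let $U$ be the finite dimensional space spanned by $\cZ$, with any norm. Let $\mathcal K\subset U^3$ be the compact set of
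triples $(u,u',v)$ such that $u$ and $u'$ have range $[0,1]$ and $\|v\|=1$. Put
$f_k=v\sum_{i<k}u^iu'^{k-1-i}$. Two distinct functions in $U$ with the same distribution have the same range, which we can
normalize to $[0,1]$. Taking $v=(u-u')/\|u-u'\|$ and comparing moments, we get a point of $\mathcal K$ with
\begin{equation}\label{moments}
\int_\Pi f_k\,(p_0+p')\,d\alpha=0\qquad\text{for all }k\geq1 .
\end{equation}

At every point of $\mathcal K$, the $f_k$ span an infinite dimensional space. To see this, restrict to the interior of
$\Pi\cap\{|x|<1,\ z<\zeta\}$. There the elements of $U$ are analytic, and restriction is injective on $U$. If $u=u'$,
then $f_k=kvu^{k-1}$ and the claim is clear. Otherwise there are arbitrarily many points at which $v\neq0$ and at which all the
values of $u$ and $u'$ are distinct. Since $f_k=v(u^k-u'^k)/(u-u')$, the claim follows by Lagrange interpolation.

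The polynomials vanishing on $\partial\Pi$ are dense in $L^2(\Pi)$. By compactness of $\mathcal K$, there are $r_0$ and
$k_0$ such that, at each point of $\mathcal K$, the equations (\ref{moments}) with $k\leq k_0$ have rank greater than $3\dim U$ in
the variable $p'\in\Pol_{r_0}$, $p'|_{\partial\Pi}=0$. This rank does not depend on $p_0$. So the solutions $(u,u',v,p')$ lie
locally in submanifolds of dimension less than that of the space of $p'$. The set of $p'$ which occur is therefore
closed and of measure zero, and its complement contains arbitrarily small rational points.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\Pi$ and $q_*$ as in Lemma \ref{polytope}. Choose $r\geq r_0$ so large that Lemma \ref{base} applies and that
$q_g\in\Pol_r$ whenever $\deg g\leq\deg q_*$. Then choose $\ve$, $g_*$ and $\mathcal U$ as in Lemma \ref{base}. The polynomial
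$g_*$ is symmetric and rational, and it has the same degree as $q_*$. Fix $s>(r+1)\max_\Pi|q_*|$. For a large integer $V$, put
$$g=g_*-Vp',\qquad p=1-\frac gV=1-\frac{g_*}V+p',\qquad q=q_*-\frac{q_{g_*}}V,$$
where $p'$ is given by Lemma \ref{generic} for $p_0=1-g_*/V$ and has norm at most $V^{-2}$.

For large $V$, we have $(g,q)\in\mathcal U$ and $s>(r+1)\max q/p$. By Lemma \ref{polytope} with $t=-1/V$, the functional
$\cL_{p,q}$ is nonnegative and has zero set $\cZ$. Let $(X,L)$ be the toric bundle over the base given by Lemma
\ref{base}. Up to a positive factor, its weights are $p$ and $q+c''p$ for some constant $c''$. Both
$\cL_{p,q+c''p}$ and $\cL_{p,q}$ vanish on constants, so $c''=0$. All the hypotheses of Lemmas \ref{reduction} and
\ref{rigid} now hold, and these lemmas give the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $(X,L)$ be as in Theorem \ref{main2}, which gives (2).

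Since $K_B$ is ample, every holomorphic vector field on $X$ is tangent to the fibres of $\pi$. These have dimension $m$,
so $T$ is a maximal torus of automorphisms. An element of $T^{\mathbb C}$ sends $\Phi^v$ to $\Phi^{v+l}$ with $l$ affine.
Also $\sup(\Phi^v-\Phi^0)=-\min v$ and $E(\Phi^v)=-\int vp$, so
$$J(\Phi^v)=\int_\Pi(v-\min v)\,p\,d\alpha+O(1).$$
As $u_0$ is not affine, $\inf_{\sigma\in T^{\mathbb C}}J(\sigma^*\Phi^{tu_0})\geq ct-C$ for some $c>0$. On the other hand,
$K(\Phi^{tu_0})\leq0$ by (\ref{upper}). Both estimates persist, up to bounded errors, when $tu_0$ is uniformly approximated by
a smooth convex function. By Theorem \ref{known}(c), there is no cscK metric in $c_1(L)$. This proves (1).

Let $\cF$ be given by (\ref{fin}), with $M(\cF)=0$. By Lemma \ref{rigid}, we have $\cF\subset\cF_u$ and
$\DuH(\cF)=\DuH(\cF_u)$ for some $u=l+cu_0$. For a nonzero $s\in R_k$, let $\chi(s)=\min_i(v_i(s)+kc_i)$, and let
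$\chi_u(s)$ be the largest $\tau$ with $s\in\cF_u^\tau R_k$. Then $\chi\leq\chi_u$, and we claim that equality holds.

Suppose that $v_i(s)+kc_i<\chi_u(s)$ for some $s\in R_k$. Consider the subspaces $s^jR_{\lfloor\ve j\rfloor}$ for large $j$. By
linear growth of $v_i$, their nonzero elements satisfy
$$\chi\leq j\big(v_i(s)+kc_i+C\ve\big),\qquad\chi_u\geq j\big(\chi_u(s)-C\ve\big).$$
Fix a small $\ve>0$. The dimensions of these subspaces grow like $j^n$. So in degree $jk+\lfloor\ve j\rfloor$, the codimension
of $\cF^\tau$ in $\cF_u^\tau$ is at least $c'j^n$ for all $\tau$ in an interval of length $c'j$, where $c'>0$. This contradicts
$\DuH(\cF)=\DuH(\cF_u)$, and hence $\cF=\cF_u$.

Suppose that $c>0$. Then $u$ is strictly convex on the segment $\{|x|<1,\ z=0,\ y=0\}$ of $\Pi$. Choose $\nu+1$ distinct
rational points $\alpha_0,\dots,\alpha_\nu$ on this segment. For sufficiently divisible $k$, choose nonzero sections
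$s_a\in R_k$ of weight $k\alpha_a$. For two of them, say $s_a$ and $s_b$, the minimum defining $\chi$ is attained by the same
valuation. Then $\chi(s_as_b)=\chi(s_a)+\chi(s_b)$, which means that
$$2u\Big(\frac{\alpha_a+\alpha_b}2\Big)=u(\alpha_a)+u(\alpha_b).$$
This contradicts strict convexity. Therefore $c=0$, and $\cF=\cF_l$ is a product. This proves (3).
\end{proof}

\end{document}
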